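\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Vortex rings with arbitrary profiles]{Uniqueness and stability of steady vortex rings with arbitrary vorticity profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study steady vortex rings of the 3D Euler equation with a nondecreasing vorticity function. We prove that every rearrangement class of a bounded nonnegative function, supported on a set of finite volume, contains exactly one such ring of each sufficiently small speed, up to translation. This ring is the energy maximizer and is orbitally stable. No regularity, non-degeneracy, symmetry or concentration is assumed. We also prove uniqueness for a prescribed doubling vorticity function with log-concave primitive. In particular, the theorem of Cao, Lai, Qin, Zhan and Zou for the powers $p\ge2$ extends to all $p\ge0$, and both of its concentration hypotheses can be dropped. Two counterexamples show that neither the restriction on the speed nor the log-concavity can be omitted.
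\end{abstract}

\maketitle

{\small{\bf Keywords:} Euler equation; Steady vortex rings; Uniqueness; Orbital stability; Rearrangements.}

\section{Introduction and main results}

Consider the incompressible Euler equations in $\R^3$,
\[
\partial_t\mathbf v+(\mathbf v\cdot\nabla)\mathbf v=-\nabla \mathsf p,\qquad \nabla\cdot\mathbf v=0 .
\]
An axisymmetric flow without swirl is determined by its potential vorticity $\zeta=\omega^\theta/r$, a function on $\Pi=\{x=(r,z):r>0\}$. We write $s=r^2/2$ and $d\nu=r\,dr\,dz=ds\,dz$. The equations become
\begin{equation}\label{euler}
\partial_t\zeta+\mathbf v\cdot\nabla\zeta=0,\qquad
\mathbf v=\frac1r(-\psi_z\mathbf e_r+\psi_r\mathbf e_z),\qquad
-\psi_{ss}-r^{-2}\psi_{zz}=\zeta .
\end{equation}
Here $\psi=\cG\zeta=\int G(\cdot,x')\zeta(x')\,d\nu(x')$, with the Green function \eqref{green}. With $dm=\zeta\,d\nu$, the circulation, impulse and energy are
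\[
\kappa=\int dm,\qquad P=\int s\,dm,\qquad E=\frac12\int\psi\,dm .
\]

\subsection{Steady vortex rings}
A \emph{vorticity function} is a nondecreasing $f:\R\to[0,\infty)$ such that $f(t)>0$ exactly when $t>0$. We put $F(t)=\int_0^tf$. A \emph{steady vortex ring} of speed $W>0$, or simply a \emph{ring}, is a function $0\not\equiv\zeta\in L^1\cap L^\infty(\nu)$ such that
\begin{equation}\label{ring}
\zeta=f(u),\qquad u=\cG\zeta-Ws-\mu,
\end{equation}
for some vorticity function $f$ and some $\mu\in\R$. Then $\zeta(r,z-Wt)$ solves \eqref{euler}. The \emph{core} is $\cC=\{u>0\}$. We do not require $f$ to be continuous or $\cC$ to be connected.

Thin rings were constructed by Fraenkel \cite{Fra}, and variational existence theories are found in \cite{FB,FT,BB,VS}. We shall use the following result.

\begin{proposition}[\cite{CWWZ}; see {\cite[Proposition 4.1]{CLQZZ}}]\label{exist}
Let $f_0$ be a vorticity function with primitive $F_0$. Suppose that $f_0$ is bounded, or that $f_0(t)=e^{o(t)}$ at infinity and $F_0(t)\le(\delta_0t+\delta_1)f_0(t)$ for some $\delta_0\in(0,1)$, $\delta_1>0$. Given $\kappa,W_0>0$, for all small $\ep$ there is a ring with $f=\ep^{-2}f_0$, circulation $\kappa$ and speed $W_0\ln\frac1\ep$. It satisfies $\zeta\le C\ep^{-2}$, and its core has diameter at most $C\ep$ and tends to $(\kappa/(4\pi W_0),0)$.
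\end{proposition}

\subsection{Earlier work on uniqueness and stability}
Hill's vortex and Norbury's rings close to it are unique \cite{AF86,AF88} and stable \cite{Choi,CQZZ}. For thin rings, the question of uniqueness goes back to Friedman and Turkington \cite{FT}. Fix $\kappa$, and take $f=\ep^{-2}t_+^p$ and $W=W_0\ln\frac1\ep$, where $t_+^0=1_{t>0}$. Uniqueness and stability were proved for $p=0$ by Cao, Qin, Yu, Zhan and Zou \cite{CQYZZ}, and for $p\ge2$ by Cao, Lai, Qin, Zhan and Zou \cite{CLQZZ}. Both papers compare only rings whose cores are assumed to have diameter $O(\ep)$ and to stay away from the axis. It is remarked in \cite{CQYZZ} that other exponents $p\neq1$ can be handled similarly. Uniqueness for general distributions is conjectured there, subject to a non-degeneracy condition on the limiting profile.

For $p=0$, Qin and Zhan \cite{QZ} recently obtained uniqueness without a concentration hypothesis, prescribing a large flux $\mu$ in place of $\kappa$. Planar dipoles with $p=1$ are treated in \cite{AJQZ}.

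For general profiles, the variational principle of Kelvin, Arnold and Benjamin has so far given stability of a whole set of maximizers \cite{BNL,CLQZZ}; see also \cite{AW}. Let $\cR(\zeta_0)$ be the set of $\nu$-rearrangements of $\zeta_0\ge0$. Its weak closure is
\[
\overline{\cR}(\zeta_0)=\Big\{\zeta\ge0:\int(\zeta-t)_+d\nu\le\int(\zeta_0-t)_+d\nu\ \text{ for all }t>0\Big\}.
\]
Let $\Sigma(\zeta_0,W)$ be the set of maximizers of $\cE=E-WP$ over $\overline\cR(\zeta_0)$, and put $\|\xi\|=\|\xi\|_{L^1(\nu)}+\|\xi\|_{L^2(\nu)}+P(|\xi|)$. A ring $\zeta$ is \emph{orbitally stable} if for each $\eta>0$ there is $\delta>0$ with the following property. If $\xi_0\ge0$, $(1+r)\xi_0\in L^\infty$ and $\|\xi_0-\zeta\|\le\delta$, then the solution $\xi(t)$ of \eqref{euler} with datum $\xi_0$ satisfies $\inf_c\|\xi(t)-\zeta(\cdot+c\mathbf e_z)\|\le\eta$ for all $t>0$. The following is a special case of \cite[Theorem 1.2]{CLQZZ}.

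\begin{proposition}[\cite{CLQZZ}]\label{crit}
Let $\zeta\ge0$ be bounded with bounded support. If $\Sigma(\zeta,W)$ is the set of $z$-translates of $\zeta\not\equiv0$, then $\zeta$ is orbitally stable.
\end{proposition}

\subsection{Main results and ideas of proof}
Uniqueness always means uniqueness up to translation in $z$. Below, $K\ge1$ is arbitrary and $\Lambda_K$ is a large constant depending only on $K$.

\subsubsection{Uniqueness in a rearrangement class}
\begin{theorem}\label{thmR}
Let $\zeta_0\ge0$, $V=\nu(\{\zeta_0>0\})\in(0,\infty)$, $\kappa=\int\zeta_0\,d\nu<\infty$ and $W>0$. Suppose that
\begin{equation}\label{hypR}
\|\zeta_0\|_\infty\le K\frac\kappa V,\qquad \frac{\kappa^3}{VW^3}\ge\Lambda_K .
\end{equation}
Then $\cR(\zeta_0)$ contains exactly one ring of speed $W$, and $\Sigma(\zeta_0,W)$ is the set of its translates.
\end{theorem}

This applies to every bounded $\zeta_0$ with $0<V<\infty$ once $W$ is small. The rings being compared may have different vorticity functions.

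\subsubsection{Uniqueness for a prescribed vorticity function}
Let $\mathcal D_K$ be the set of nondecreasing $\Theta:(0,\infty)\to(0,\infty)$ with $\Theta(2t)\le K\Theta(t)$.

\begin{theorem}\label{thmF}
Let $\kappa,W>0$, and let $f$ be a vorticity function with
\begin{equation}\label{hypF}
f|_{(0,\infty)}\in\mathcal D_K,\qquad \kappa^2W^{-3}f(\kappa^2/W)\ge\Lambda_K .
\end{equation}
If $F$ is log-concave, that is, $f/F$ is nonincreasing on $(0,\infty)$, then there is at most one ring with vorticity function $f$, circulation $\kappa$ and speed $W$.
\end{theorem}

\subsubsection{Stability}
\begin{theorem}\label{thmS}
A ring $\zeta$ of speed $W$ is orbitally stable if \eqref{hypR} holds with $\zeta_0=\zeta$, or if \eqref{hypF} holds.
\end{theorem}

Log-concavity is not needed here. All the rings of Proposition \ref{exist} satisfy \eqref{hypR} with a fixed $K$ when $\ep$ is small, so each of them is stable. The choice $f_0=e^{-1/t}1_{t>0}$ gives stable rings of class $C^\infty$. For powers, Proposition \ref{exist} and Theorems \ref{thmF} and \ref{thmS} give the following improvement of \cite[Theorems 1.6 and 1.8]{CLQZZ}.

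\begin{corollary}
Let $p\ge0$ and $\kappa,W_0>0$. For all small $\ep$ there is exactly one ring with $f=\ep^{-2}t_+^p$, circulation $\kappa$ and speed $W_0\ln\frac1\ep$. It is orbitally stable.
\end{corollary}

\subsubsection{The role of the hypotheses}
One might hope that Theorem \ref{thmR} holds at all speeds, or that Theorem \ref{thmF} holds without a condition on the shape of $f$. Both statements are false.

\begin{theorem}\label{thmN}
Let $\ep$ be small and $W=\frac1{4\pi}\ln\frac1\ep$.
\begin{itemize}
\item[(a)] For $f=\ep^{-2}(1_{t>0}+1_{t>2/25})$ there are three orbitally stable rings of circulation $1$ and speed $W$, no two of which are translates.
\item[(b)] There is a bounded $\zeta_0$ with $\kappa=2$ and $V=\ep^2$ such that $\Sigma(\zeta_0,W)$ contains two rings of $\cR(\zeta_0)$ which are not translates. Thus $\Lambda_K$ in Theorem \ref{thmR} cannot be independent of $K$.
\end{itemize}
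\end{theorem}

In (b), one of the two maximizers concentrates on two coaxial circles. We do not settle uniqueness for $f=\lambda t_+^p$ at intermediate values of the parameters, which is open even for $p=0$ \cite{QZ}.

The proof of uniqueness has three steps. First we show that every ring under consideration is thin. This rests on a universal bound for the height of the core, and on a weighted Pohozaev identity combined with the isoperimetric inequality in the manner of \cite{Lions,KP}. A height bound for patches was obtained by another method in \cite{QZ}. Next we show that the level sets are nearly circular at all scales, by a finite induction on the values of the vorticity. This replaces smoothness of $f$. Finally we study the normalized difference of two rings, as in \cite{CGPY,CLQZZ}, subtracting polar graphs as is done for a single patch in \cite{QZ}. We centre each ring at the maximum point of its own $u$. This removes the translation modes, so no refined approximate solution is needed.

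Section \ref{s2} contains estimates for general rings. Uniqueness is proved in Section \ref{s3}, existence and stability in Section \ref{s4}, and Theorem \ref{thmN} in Section \ref{s5}. The appendices treat symmetry and the radial problem.

\section{General estimates for vortex rings}\label{s2}

\subsection{The Green function and Pohozaev identities}
With $d=|x-x'|$ and $\varrho=d^2/(rr')$,
\begin{equation}\label{green}
G(x,x')=\sqrt{rr'}\,\Phi(\varrho),\qquad
\Phi(\varrho)=\frac1{2\pi}\int_0^\pi\frac{\sin^2\theta\,d\theta}{(2-2\cos\theta+\varrho)^{3/2}} .
\end{equation}
Thus $\psi/r^2$ is the Newtonian potential of $\zeta$ in $\R^5=\R^4\times\R$, as observed by Ni \cite{Ni}. Clearly $0<-\varrho\Phi'\le\frac32\Phi\le C\varrho^{-3/2}$. The classical expansions of the complete elliptic integrals give
\begin{equation}\label{exp}
\Phi=\Phi_1\ln(1/\varrho)+\Phi_2,\qquad \Phi_1,\Phi_2\text{ analytic near }0,\quad \Phi_1(0)=1/(4\pi).
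\end{equation}
Put $k=-\Phi'(\varrho)/\sqrt{rr'}>0$ and $J=G-sG_s$. Then
\begin{equation}\label{der}
G_z=-2k(z-z'),\qquad rG_r=\tfrac12G-k\big(r^2-r'^2-(z-z')^2\big).
\end{equation}
Considering $d<r/2$ and $d\ge r/2$ separately, we obtain
\begin{equation}\label{Gb}
G\le Cr\Big(1+\ln_+\frac rd\Big),\qquad G+r|\nabla_xG|\le\frac{Cr^2}d,\qquad G+|J|+d|G_z|\le\frac{Css'}{d^3}.
\end{equation}
Also $|J|\le CG+Cr^2|r-r'|d^{-2}1_{d<r/2}$. Integration in $z'$ gives, for $s\ne s'$,
\begin{equation}\label{Gi}
\int_\R G\,dz'=\min(s,s'),\qquad \int_\R J\,dz'=s'1_{s'<s},\qquad \int_\R|J|\,dz'\le C\min(s,s').
\end{equation}
The scaling $\zeta\mapsto ab^3\zeta(b\,\cdot)$ preserves rings. It sends $(\kappa,W,P)$ to $(a\kappa,abW,ab^{-2}P)$.

\begin{lemma}\label{basic}
Every ring has $\mu\ge0$ and a bounded core. After a translation, $\psi$ is even in $z$ and $\psi_z<0$ for $z>0$. Moreover,
\begin{equation}\label{poh}
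\int F(u)\,d\nu=\iint k(z-z')^2dm\,dm',\qquad 2WP=E+3\int F(u)\,d\nu,
\end{equation}
and for every smooth $\alpha=\alpha(r)$,
\begin{multline}\label{poha}
\int\alpha\Big(Wr^2-\frac\psi2\Big)dm+\frac12\iint k\,(\alpha(r)-\alpha(r'))(r^2-r'^2)\,dm\,dm'\\
=\iint k\,\alpha(r)(z-z')^2dm\,dm'+\int(2\alpha+r\alpha_r)F(u)\,d\nu .
\end{multline}
\end{lemma}

\begin{proof}
If $\mu<0$, then $\zeta\ge f(|\mu|/2)$ on an infinite strip along the axis, contrary to $\zeta\in L^1$. So $\mu\ge0$ and $\psi>Ws$ on $\cC$. By \eqref{Gb}, $\psi\le Cr\ln(2+r)$, and $\psi/r^2\to0$ as $|z|\to\infty$ with $r$ bounded. Hence $\cC$ is bounded. The symmetry follows from Lemma \ref{mp}, applied to $\psi/r^2$ in $\R^5$.

For the identities, integrate $X\cdot\nabla F(u)=\zeta X\cdot\nabla u$ against $\nu$ for $X=z\mathbf e_z$, $X=x$ and $X=\alpha r\mathbf e_r$. Then use \eqref{der} and symmetrize in $x,x'$.
\end{proof}

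From now on all rings are translated as in this lemma. In particular, the level sets of $u$ are null sets.

\subsection{The height of the core}
\begin{lemma}\label{height}
There is an absolute constant $C$ such that every ring satisfies
\[
\cC\subset\{|z|\le C(P/W)^{1/3}\},\qquad \kappa^3\le CW^2P .
\]
\end{lemma}

\begin{proof}
Scale so that $W=P=1$. The functions
\[
q(z)=\int s\zeta(s,z)\,ds,\qquad e(z)=\iint\min(s,s')\zeta(s,z)\zeta(s',z)\,ds\,ds'
\]
are even and nonincreasing in $|z|$, and $\int q=1$. For $0<h\le z$ set
\[
T=T(z,h)=\int_{|z'-z|>h}\frac{q(z')+q(z)}{|z-z'|^3}\,dz',\qquad \mathcal F=\int F(u(s,z))\,ds .
\]
We claim that
\begin{align}
q(z)&\le e(z-h)+Cq(z)T,\label{h1}\\
2\mathcal F&\ge e(z+h)-Cq(z)T,\label{h2}\\
2\mathcal F&\le\tfrac12e(z)+C\big(e(z-h)-e(z+h)\big)+Cq(z)T.\label{h3}
\end{align}
Since $\psi\ge s$ on $\cC$, we have $q(z)\le\int\psi\zeta\,ds$. Splitting the integral defining $\psi$ at $|z'-z|=h$ and using \eqref{Gb} and \eqref{Gi}, we get \eqref{h1}.

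Next, integrate $\partial_zF(u)=\zeta\psi_z$ over the region above height $z$. By antisymmetry of $G_z$,
\[
\mathcal F=\iint_{z_1>z>z_2}|G_z(x_1,x_2)|\,dm(x_1)\,dm(x_2).
\]
Keep only $z_1-z_2<h$, where both densities are at least $\zeta(\cdot,z+h)$. With $t=z_1-z_2$ we have $\int_0^ht|G_z|\,dt\ge\frac12\min(s,s')-Css'h^{-2}$. This proves \eqref{h2}.

Finally, $\mathcal F=-\int su_s\zeta\,ds$, and $\mathcal F\le\int(u+\mu)\zeta\,ds$ because $f$ is nondecreasing. Adding these,
\[
2\mathcal F\le\int(\psi-s\psi_s)\zeta\,ds=\tfrac12e(z)+\iiint J\,\zeta(s,z)\big(\zeta(s',z')-\zeta(s',z)\big)\,ds\,ds'dz'.
\]
For $|z'-z|\le h$, the last difference is bounded in modulus by $\zeta(s',z-h)-\zeta(s',z+h)$. So \eqref{Gb} and \eqref{Gi} give \eqref{h3}.

Consequently there are absolute constants $\eta>0$ and $\vartheta\in(0,1)$ such that
\begin{equation}\label{h4}
T(z,h)\le\eta\quad\Longrightarrow\quad q(z)\le2e(z-h),\quad e(z+h)\le\vartheta e(z-h).
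\end{equation}
We have $q(2)\le1/4$. By \eqref{poh}, $4\ge2E\ge\int_{-1}^1\!\int\psi\zeta\,ds\,dz\ge2e(2)-Cq(2)^2$, so $e(2)\le C$.

Let $h_j=L\vartheta^{j/4}$, $a_0=2$ and $a_{j+1}=a_j+2h_j$. Suppose that $T(a_i+h_i,h_i)\le\eta$ for $i<j$. Then \eqref{h4} gives $e(a_i)+q(a_i)\le C\vartheta^i$ for $i\le j$. Splitting the integral at the points $a_i$, we find
\[
T(a_j+h_j,h_j)\le L^{-3}+C\sum_{i\le j}q(a_i)h_i^{-2}\le CL^{-2}\le\eta
\]
for a large absolute $L$. By induction $e(a_j)\to0$. Since $\sup a_j\le C$, the core lies in $\{|z|\le C_0\}$ with $C_0$ absolute.

For the second assertion, $\int u_s\,dm=0$ and integration by parts give
\[
\kappa=\int\psi_s\,dm=\frac12\int\psi_s(0,z)^2dz+\int\frac{\psi_z^2}{4s^2}\,d\nu .
\]
Since $\psi_s(0,z)=\frac12\int r'^2(r'^2+(z-z')^2)^{-3/2}dm'$, it follows that
\[
m(\{r\le1\})\le C\int_{|z|\le C_0+1}\psi_s(0,z)\,dz\le C\sqrt\kappa .
\]
As $m(\{r>1\})\le2$, we conclude that $\kappa\le C$.
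\end{proof}

\subsection{A pointwise bound}
\begin{lemma}\label{point}
Let $\zeta\ge0$ be bounded with bounded support and $\int dm\le2$. Let $u=\cG\zeta-Ws-\mu$ with $W,\mu\ge0$. Suppose that $\Theta\in\mathcal D_K$ and $\Theta(t)\,\nu(\{u>t\})\le1$ for all $t>0$. Then, with an absolute constant $C$,
\begin{equation}\label{pt}
u(x)\le Cr+Cr\int\ln_+\frac{\rho}{|x-x'|}\,dm',\qquad \rho=\min\Big\{\frac r2,\frac2{\sqrt{r\Theta(r)}}\Big\}.
\end{equation}
If in addition $\zeta\le K\Theta(u)1_{u>0}$, then $u\le C_Kr$.
\end{lemma}

\begin{proof}
If $\rho=r/2$, use $u\le\psi$ and \eqref{Gb}. Otherwise, the part of $B_\rho(x)$ where $u>r$ has area at most $\rho^2/2$. So $D=\{x''\in B_\rho(x):r''<r,\ u(x'')\le r\}$ has area at least $\rho^2$. For $x''\in D$ we have $u(x)\le r+\psi(x)-\psi(x'')$. Averaging over $D$ gives \eqref{pt}, because
\[
\frac1{\rho^2}\int_{B_\rho(x)}|G(x,x')-G(x'',x')|\,dx''\le C\int_{B_\rho(x)}\frac{|\nabla G(x'',x')|}{|x-x''|}\,dx''\le Cr\Big(1+\ln_+\frac\rho{|x-x'|}\Big).
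\]
Now let $S=\sup u_+/r<\infty$. Under the additional hypothesis, the Lebesgue density of $m$ on $B_\rho(x)$ is at most $(2+S)^{C_K}\rho^{-2}$. Then \eqref{pt} yields $S\le C_K\ln(2+S)$, which bounds $S$.
\end{proof}

\section{Uniqueness of vortex rings}\label{s3}

We say that a ring is \emph{controlled} by $\Theta\in\mathcal D_K$ if
\[
\zeta\le K\Theta(u)\ \text{ on }\cC,\qquad \Theta(t)\,\nu(\{u>t\})\le\kappa\ \text{ for }t>0,
\]
and we then put $\Lambda=\kappa^2W^{-3}\Theta(\kappa^2/W)$. This notion and the number $\Lambda$ are invariant under scaling. In Theorem \ref{thmR} we take $\Theta\equiv\kappa/V$, and in Theorem \ref{thmF} we take $\Theta=f$.

Throughout this section we consider sequences of controlled rings with $K$ fixed and $\Lambda\to\infty$. We suppress the index and pass to subsequences freely. Constants may depend on the sequence but not on the index. We write $N(y)=\frac1{2\pi}\ln\frac1{|y|}$.

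\subsection{Concentration by blowing up}
\begin{proposition}\label{conc}
Normalize so that $\kappa=\int r^2dm=1$, and put $\ep=\Theta(1)^{-1/2}$. Then $\ep\to0$ and
\begin{equation}\label{thin}
\zeta\le C\ep^{-2},\qquad \cC\subset B_{C\ep}((1,0)),\qquad 4\pi W=\ln\tfrac1\ep+O(1).
\end{equation}
If $x_*$ is a maximum point of $u$, then $u(x_*+\ep y)\to U_\infty$ in $C^1_{\rm loc}$ and $\ep^2\zeta(x_*+\ep y)\to\omega_\infty$ in $L^1$. Here $U_\infty-N*\omega_\infty$ is constant, $U_\infty$ is radial and strictly decreasing, and $\omega_\infty$ is radial and nonincreasing.
\end{proposition}

\begin{proof}
\emph{Step 1. The core carries energy.} By Lemma \ref{height}, $W\ge c$, and $|z|\le CW^{-1/3}$ on $\cC$. Hence $\Lambda\le CW^{-3}\ep^{-2}$, so $\ep\to0$ and $W\ep\to0$. By Lemma \ref{point},
\begin{equation}\label{ub}
u\le Cr,\qquad \zeta\le C\ep^{-2}(1+r)^C .
\end{equation}
Let $I=\int u\,dm$. Then $\int F(u)\,d\nu\le I\le C$. From $2E=I+W/2+\mu$ and \eqref{poh} we get
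\begin{equation}\label{mu}
W=E+3\int F(u)\,d\nu,\qquad \mu=\tfrac32W-I-6\int F(u)\,d\nu .
\end{equation}
Take $\alpha=(r^2-1)/(r^2+1)$ in \eqref{poha}, and substitute $\psi=u+Ws+\mu$. Since $r\alpha_r\le1$,
\begin{equation}\label{var}
\frac{3W}4\int\frac{(r^2-1)^2}{r^2+1}\,dm+\iint\frac{k\,(r^2-r'^2)^2}{(1+r^2)(1+r'^2)}\,dm\,dm'\le\int F(u)\,d\nu+CI\sup_\cC|\alpha| .
\end{equation}
Suppose that $I\to0$. Then $m$ concentrates on $\{|r-1|\le\frac12,\ |z|\le C\}$, where $k|x-x'|^2\ge c$. Adding the first identity in \eqref{poh} to \eqref{var} gives $c\le CI$, a contradiction. So $I\ge c$.

\emph{Step 2. A first blow-up.} By \eqref{ub}, the region $r\notin[\eta,1/\eta]$ contributes at most $C\eta$ to $I$. Hence there are points $x_0=(r_0,0)$ with $c\le r_0\le C$ and $u(x_0)\ge c$.

Let $U(y)=u(x_0+\ep y)$. By \eqref{Gb} and \eqref{ub}, $\nabla U$ is locally bounded, and $\int_{B_L}|\nabla U|\le CL+o(1)$ for each $L$. Thus $U\to U_\infty$ in $C^1_{\rm loc}$, where $-\Delta U_\infty=\omega_\infty$ is nonnegative, bounded and integrable. The harmonic field $\nabla U_\infty-\nabla N*\omega_\infty$ has $L^1(B_L)$ norm $O(L)$, so it vanishes.

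The sets $\{U_\infty>t\}$, $t>0$, have finite area, and $U_\infty(0)>0$. Hence $\omega_\infty\not\equiv0$, and
\[
U_\infty(y)-U_\infty(0)=\frac1{2\pi}\int\ln\frac{|y'|}{|y-y'|}\,\omega_\infty(y')\,dy'\to-\infty\qquad(|y|\to\infty).
\]
Fix $L$ with $U_\infty\le-1$ for $|y|\ge L$. Then $\omega_\infty$ is supported in $B_L$. The set $\cC_1=\cC\cap B_{L\ep}(x_0)$ is a union of components of $\cC$, and $\kappa_1=m(\cC_1)\ge c$. In particular $W\ge E\ge c\ln\frac1\ep$.

\emph{Step 3. The core shrinks to a point.} Since $W\to\infty$, the height bound and \eqref{var} give $m\rightharpoonup\delta_{(1,0)}$. For $x\in\cC$ and $0<\delta<1$, it follows from \eqref{mu}, \eqref{Gb} and \eqref{ub} that
\[
c(1+r^2)\ln\tfrac1\ep\le\mu+Ws\le\psi(x)\le Cr\Big(1+\ln_+\frac r\delta+m(B_\delta(x))\ln\frac{2+r}\ep\Big).
\]
So eventually $r\le C$ and $m(B_\delta(x))\ge c$ for all $x\in\cC$. Therefore $\cC$ shrinks to $(1,0)$.

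\emph{Step 4. We have $\kappa_1\to1$.} Now $k|x-x'|^2\to\frac1{4\pi}$ uniformly on $\cC\times\cC$. Adding \eqref{var} and the first identity in \eqref{poh}, we get
\[
\int F(u)\,d\nu\ge\frac1{8\pi}-o(1).
\]
Let $\cC'$ be any union of components of $\cC$. Let $A(t)$ and $M(t)$ be the $\nu$-measure and the $m$-measure of $\cC'\cap\{u>t\}$. Testing the equation with $(u-t)_+1_{\cC'}$ gives
\[
M(t)=-\frac d{dt}\int_{\cC'\cap\{u>t\}}(u_s^2+r^{-2}u_z^2)\,ds\,dz .
\]
By the coarea formula and the Cauchy--Schwarz and isoperimetric inequalities in the $(s,z)$-plane, $4\pi A\le-(1+o(1))MA'$ for a.e.\ $t>0$. Since $M'=fA'$ a.e.,
\[
\int_{\cC'}F(u)\,d\nu=\int_0^\infty fA\,dt\le\frac{1+o(1)}{8\pi}\,m(\cC')^2 .
\]
Applying this to $\cC_1$ and $\cC\setminus\cC_1$, we get $\kappa_1^2+(1-\kappa_1)^2\ge1-o(1)$. As $\kappa_1\ge c$, this forces $\kappa_1\to1$.

\emph{Step 5. Conclusion.} By \eqref{mu}, $W\le C\ln\frac1\ep$. Suppose that there are $x\in\cC$ with $d=|x-x_0|\gg\ep$. By \eqref{exp},
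\[
u(x)-u(x_0)\le\frac1{2\pi}\int\sqrt{rr'}\ln\frac{|x_0-x'|}{|x-x'|}\,dm'+Cd\ln\tfrac1\ep+C .
\]
The logarithm is at most $C-\ln(d/\ep)$ on $\cC_1$. Elsewhere it is at most $\ln(2d/\ep)+\ln_+(\ep/|x-x'|)$. Also $d\ln\frac1\ep=o(\ln(d/\ep))$, since $d\to0$. Hence $u(x)\to-\infty$, which is absurd.

Thus $\operatorname{diam}\cC\le C\ep$. The normalization now gives $\cC\subset B_{C\ep}((1,0))$ and $4\pi E=\ln\frac1\ep+O(1)$, so \eqref{thin} holds.

Repeat Step 2 with $x_0=x_*$. By Helly's theorem, the functions $\min(\ep^2f,C)$ converge to a nondecreasing $g$, and $g(U_\infty-0)\le\omega_\infty\le g(U_\infty+0)$. By Lemma \ref{mp}, $U_\infty$ is radial and strictly decreasing about its maximum point $0$. Its level sets are null, so the vorticities converge in $L^1$.
\end{proof}

\subsection{Improved asymptotics near the centre}
Write $x_*=(a,0)$, so that $a\to1$. We use the coordinates
\begin{equation}\label{coord}
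r^2=a^2(1+2\ep_ay_1),\qquad z=a\ep_ay_2,\qquad \ep_a=a^{-3/2}\ep,
\end{equation}
in which $d\nu=\ep^2dy$. Put $U(y)=u(x)$ and $\omega(y)=\ep^2\zeta(x)$. Then $\int\omega\,dy=1$ and
\begin{equation}\label{Ueq}
-\partial_1^2U-(1+2\ep_ay_1)^{-1}\partial_2^2U=a\omega,\qquad \nabla U(0)=0 .
\end{equation}
We still have $U\to U_\infty$ and $\omega\to\omega_\infty$. Fix a disc $B=B_L$ such that $\operatorname{supp}\omega\subset B_{L/4}$.

For $t>0$, the set $A_t=\{\omega>t\}$ is a superlevel set of $U$. Define $\rho_t$ by $|A_t|=\pi\rho_t^2$. Let $\bar\omega=\int_0^\infty1_{B_{\rho_t}}dt$, and let $\bar U$ be the radial solution of $-\Delta\bar U=a\bar\omega$ with $\bar U(0)=U(0)$. Then $\nabla\bar U=-\Omega(|y|)y$, where $\Omega$ is nonincreasing, $\rho^2\Omega(\rho)$ is nondecreasing, and $c\le\Omega\le C$ on $B$.

The profile may have jumps at radii which tend to zero, and these are invisible in $\omega_\infty$. The next result covers such scales as well.

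\begin{proposition}\label{round}
Uniformly on $B$, $\nabla U(y)=-\Omega(|y|)y+o(1)|y|$. If $\rho_t>0$, then $\partial A_t$ is a polar graph $|y|=R(t,\theta)$, and $R=(1+o(1))\rho_t$ uniformly in $t$ and $\theta$.
\end{proposition}

\begin{proof}
Let $\phi=U-\bar U$. Then $\phi(0)=0$, $\nabla\phi(0)=0$ and $\phi\to0$ in $C^1_{\rm loc}$. Put
\[
N_1(y,y')=N(y-y')-N(y')+y\cdot\nabla N(y'),\qquad h_t(y)=\int N_1(y,y')(1_{A_t}-1_{B_{\rho_t}})(y')\,dy'.
\]
By \eqref{Ueq}, $-\Delta\phi=a(\omega-\bar\omega)+O(\ep|y||D^2U|)$, and $D^2U$ is bounded in $L^4(2B)$. The norm of $y'\mapsto|y'|N_1(y,y')$ in $L^{4/3}(2B)$ is at most $C|y|^2$. Moreover, $\phi+\int_{2B}N_1(\cdot,y')\Delta\phi(y')\,dy'$ is harmonic in $2B$, tends to zero, and vanishes at $0$ with its gradient. Therefore
\begin{equation}\label{rep}
\phi(y)=a\int_0^{\sup\omega}h_t(y)\,dt+o(1)|y|^2\qquad\text{on }B .
\end{equation}

\emph{Step 1. Estimates for one level.} Since $|\nabla N*1_A|\le C|A|^{1/2}$,
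\begin{equation}\label{ht1}
|h_t(y)|\le C\rho_t|y| .
\end{equation}
The integral of $|N_1(y,\cdot)|$ along $\partial B_\rho$ is at most $C|y|\min(1,|y|/\rho)$. Say that $A_t$ has \emph{width} $w$ if $A_t\triangle B_{\rho_t}\subset\{||y|-\rho_t|\le w\}$. Then
\begin{equation}\label{ht2}
|h_t(y)|\le Cw|y|\min(1,|y|/\rho_t)\qquad\text{if $A_t$ has width }w\le\rho_t/2 .
\end{equation}
Suppose that
\begin{equation}\label{boot}
|\phi(y)|\le\gamma|y|^2+\ell|y|\qquad\text{on }B,
\end{equation}
with $\ell\ge0$ and $\gamma\ge0$ below a small fixed constant. Since $\Omega\ge c$, we have $U(y)>U(y')$ whenever $|y'|-|y|>C(\gamma|y'|+\ell)$. As $A_t$ is a superlevel set of area $\pi\rho_t^2$, it follows that
\begin{equation}\label{width}
A_t\text{ has width }C(\gamma\rho_t+\ell).
\end{equation}
Use \eqref{ht2} when $\rho_t/\ell$ is large, and \eqref{ht1} otherwise. We find that \eqref{boot} implies
\begin{equation}\label{ht3}
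|h_t(y)|\le C_1(\gamma|y|^2+\ell|y|)\qquad\text{for all }t .
\end{equation}

\emph{Step 2. Induction on the level.} Let $S(t_0)$ be the statement that $\int_0^{t_0}|h_t|\,dt\le o(1)|y|^2$ on $B$. Then $S(0)$ is trivial. Assume $S(t_0)$, and set $t_1=t_0+1/(4C_1)$ and $\ell_1=\rho_{t_1}$. We prove $S(t_1)$.

By \eqref{rep} and \eqref{ht1}, there are numbers $\gamma\to0$ with
\[
|\phi|\le\frac\gamma2|y|^2+2\int_{t_0}^{t_1}|h_t|\,dt+C\ell_1|y| .
\]
Let $\ell\ge0$ be the least number for which \eqref{boot} holds with this $\gamma$. Then \eqref{ht3} gives $\ell\le\ell/2+C\ell_1$. Hence
\begin{equation}\label{neck}
|\phi|\le o(1)|y|^2+C\ell_1|y| .
\end{equation}
We claim that in fact
\begin{equation}\label{neck2}
|\phi|\le o(1)\big(|y|^2+\ell_1|y|\big).
\end{equation}
This is clear if $\ell_1=0$ or $\ell_1\ge c$, so let $0<\ell_1\to0$. By \eqref{neck} and \eqref{Ueq},
\[
\ell_1^{-2}\big(U(\ell_1y)-U(0)\big)\to Z,\qquad \ell_1^{-2}\big(\bar U(\ell_1y)-U(0)\big)\to\bar Z\qquad\text{in }C^1_{\rm loc}(\R^2),
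\]
and $|Z-\bar Z|\le C|y|$. By Helly's theorem, $\rho_t/\ell_1\to R_t\in[0,\infty]$ for all $t$.

If $R_t=\infty$, the sets $A_t/\ell_1$ exhaust the plane, by \eqref{width}. This happens for all small $t$, since then $\rho_t\ge c$. So $-\Delta Z\ge c$, and the level sets of $Z$ are null. If $R_t<\infty$, the sets $A_t/\ell_1$ stay bounded, and hence converge in measure to the superlevel set of $Z$ of area $\pi R_t^2$. Thus Lemma \ref{liou} applies. Since $Z(0)=0$ and $\nabla Z(0)=0$, it gives $Z=\bar Z$.

This proves \eqref{neck2} for $|y|\le T\ell_1$, for each fixed $T$. For $|y|\ge T\ell_1$, \eqref{neck} gives $|\phi|\le(o(1)+C/T)|y|^2$. So \eqref{neck2} holds.

For $t\le t_1$ we have $\rho_t\ge\ell_1$. By \eqref{neck2} and \eqref{width}, $A_t$ has width $o(1)\rho_t$, and \eqref{ht2} gives $S(t_1)$.

\emph{Step 3. Conclusion.} After a bounded number of steps the level exceeds $\sup\omega$. Then \eqref{rep} gives $|\phi|\le o(1)|y|^2$. The functions $\rho^{-2}\phi(\rho\,\cdot)$ are therefore uniformly small on $B_2$, and their Laplacians are bounded in $L^4(B_2)$. By interpolation $|\nabla\phi|\le o(1)|y|$. The last assertion follows from this and \eqref{width}.
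\end{proof}

\subsection{The proof of uniqueness}
We now prove Theorem \ref{thmF} and the uniqueness part of Theorem \ref{thmR}. If either fails, there is a sequence of pairs of rings $\zeta_1\ne\zeta_2$ with common $\kappa=1$, $W$ and $\Theta$, and with $\Lambda\to\infty$. We are in one of two cases:
\begin{itemize}
\item[(R)] $\zeta_1$ and $\zeta_2$ are rearrangements of each other;
\item[(F)] they have the same vorticity function $f=\Theta$, and $F$ is log-concave.
\end{itemize}
Scale and relabel so that $\int r^2dm_1=1$ and $\int r^2dm_2=b^2\ge1$. By Proposition \ref{conc},
\[
8\pi W=\ln\Theta(1)+O(1)\to\infty,\qquad 8\pi Wb=\ln\big(b^3\Theta(b)\big)+O(1).
\]
Thus $W(b-1)\le C\ln b+C$, and $b\to1$.

Put $\ep=\Theta(1)^{-1/2}$. Describe each ring in its own coordinates \eqref{coord}, with $a=a_i\to1$ and $\ep_i=a_i^{-3/2}\ep$. Proposition \ref{round} applies to both pairs $(U_i,\omega_i)$. Set
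\[
\phi=U_1-U_2,\qquad \chi=\omega_1-\omega_2,\qquad \tau=a_1-a_2 .
\]
Then $\nabla\phi(0)=0$ and $\int\chi=0$.

In case (R) we add a constant to $U_2$ so that $\phi(0)=0$. In case (F), $\omega_i=g(U_i)$ with $g=\ep^2f\in\mathcal D_K$ and $g(1)=1$. Log-concavity implies that $f$ is locally Lipschitz on $(0,\infty)$, with $f'\le f^2/F\le2Kf/t$. So $g$ converges locally uniformly on $(0,\infty)$. In both cases the two rings have the same limit $(U_\infty,\omega_\infty)$; in case (F) this is Lemma \ref{rad}(i).

Since $U_i\in W^{2,4}_{\rm loc}$, the following number is finite:
\[
\cN=|\phi(0)|+\sup_{y\in B\setminus\{0\}}|y|^{-3/2}|\phi(y)-\phi(0)| .
\]

\emph{Step 1. The difference of the vorticities.} Up to null sets, $\{\omega_i>t\}=\{U_i>c_i(t)\}=\{|y|<R_i(t,\theta)\}$. Let $\rho_t$ and $\Omega$ refer to the second ring, and put $d(t)=c_1(t)-c_2(t)$. Then
\[
\phi(R_1e^{i\theta})-d(t)=U_2(R_2e^{i\theta})-U_2(R_1e^{i\theta}).
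\]
Whenever $R_1,R_2=(1+o(1))\rho_t$, Proposition \ref{round} gives
\begin{equation}\label{layer}
\frac{R_1^2-R_2^2}2=\frac{1+o(1)}{\Omega(\rho_t)}\big(\phi(R_1e^{i\theta})-d(t)\big).
\end{equation}

In case (R) this holds uniformly for all $t$ with $\rho_t>0$, and the left side has zero mean in $\theta$. So $d(t)$ is a mean of $\phi(R_1e^{i\theta})$ with weights $1+o(1)$.

In case (F), $d=0$. For any fixed $t_*\in(0,U_\infty(0))$, \eqref{layer} holds for $t<g(t_*)$, and there $\rho_t\ge c$. The remaining levels contribute at most $C|\phi|$ to $\chi$, by the Lipschitz bound on $g$.

For the levels covered by \eqref{layer}, $|R_1^2-R_2^2|\le C\cN\rho_t^{3/2}$. A disc of radius $\sigma$ meets the region between the two graphs for a set of angles of measure at most $C\sigma/\rho_t$. Integrating in $t$, we obtain in both cases
\begin{equation}\label{growth}
\int_{B_\sigma(y)}|\chi|\le C\cN\sigma(|y|+\sigma)^{1/2},\qquad \sup_{y\in B}\int\big(1+|\ln|y-y'||\big)|\chi(y')|\,dy'\le C\cN .
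\end{equation}

We also need the kernels in the coordinates \eqref{coord}. There $G=aG_{\ep_a}(y,y')$ and $k(z-z')^2=aD_{\ep_a}(y,y')$, where $G_\delta$ and $D_\delta$ depend only on the parameter $\delta=\ep_a$. We have $\varrho=\delta^2|y-y'|^2\Xi$ with $\Xi=1+O(\delta)$ and $\partial_\delta\Xi=O(1)$. So by \eqref{exp}, on $B\times B$,
\begin{equation}\label{ker}
\begin{gathered}
G_\delta=\tfrac1{2\pi}\ln\tfrac1\delta+\Phi_2(0)+N(y-y')+S_\delta,\\
|S_\delta|+|\delta\partial_\delta S_\delta|\le C\delta\big(\ln\tfrac1\delta+|\ln|y-y'||\big),\qquad |D_\delta|+|\delta\partial_\delta D_\delta|\le C .
\end{gathered}
\end{equation}
Note that $|\ln(\ep_1/\ep_2)|\le C|\tau|$.

\emph{Step 2. We have $\cN\le C|\tau|$.} Suppose instead that $\cN>0$ and $\tau=o(\cN)$.

Assume first that $\|\phi\|_{L^\infty(B)}\ge c\cN$. The function $U_i-a_i\int G_{\ep_i}\omega_i\,dy'$ is affine in $y$. Hence, by \eqref{growth} and \eqref{ker},
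\[
\phi=N*\chi+\text{an affine function}+o(\cN)\qquad\text{on }B .
\]
By \eqref{growth}, the functions $N*\chi/\cN$ are uniformly H\"older continuous. So $\phi/\cN$ converges uniformly on $B$ to a nonzero function $\hat\phi=N*\hat\chi+\text{affine}$. Here $\hat\chi$ is a compactly supported measure of total mass zero, and the formula extends $\hat\phi$ to $\R^2$. Also $\hat\phi-\hat\phi(0)=O(|y|^{3/2})$ at $0$.

Pass to the limit in \eqref{layer} against test functions supported away from $0$. In case (F), take $t_*$ close to $U_\infty(0)$ for this purpose. The image of $dt$ under $t\mapsto\rho_t$ is minus the derivative of the radial profile. We obtain
\begin{equation}\label{lin}
-(\rho\hat\phi_\rho)_\rho-\frac{\hat\phi_{\theta\theta}}\rho=-\frac{\hat\omega'(\rho)}{\hat\Omega(\rho)}\,(\hat\phi-\hat d\,),\qquad \hat\Omega(\rho)=\frac1{\rho^2}\int_0^\rho\hat\omega(\sigma)\sigma\,d\sigma,
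\end{equation}
for $\rho>0$, where $\hat\omega=\omega_\infty$ and $\hat\omega'$ is a measure. In case (R), $\hat d$ is the angular mean of $\hat\phi$. In case (F), $\hat d=0$.

The Fourier modes of $\hat\phi$ of order $j\ge1$ are $O(\rho^{3/2})$ at $0$, and those with $j\ge2$ decay at infinity. They vanish by Lemma \ref{modes}. In case (R) the radial mode $w$ satisfies $(\rho w')'=0$ and $w=O(\rho^{3/2})$, so $w=0$. In case (F) it is constant outside the support of $\omega_\infty$, so $w=0$ by Lemma \ref{rad}(ii). Thus $\hat\phi=0$, a contradiction.

Assume now that $\|\phi\|_{L^\infty(B)}=o(\cN)$. Then there are points $y_0$ with $0<\ell=|y_0|\to0$ and $|\phi(y_0)-\phi(0)|\ge\frac12\cN\ell^{3/2}$. Consider
\[
\tilde\phi(y)=\frac{\phi(\ell y)-\phi(0)}{\cN\ell^{3/2}},\qquad\text{so that}\quad|\tilde\phi(y)|\le|y|^{3/2}.
\]
Subtracting the equations \eqref{Ueq} gives
\[
-\partial_1^2\tilde\phi-(1+2\ep_1\ell y_1)^{-1}\partial_2^2\tilde\phi=a_1\ell^{1/2}\cN^{-1}\chi(\ell y)+\tilde e,\qquad \|\tilde e\|_{L^4(B/\ell)}\le C|\tau|/\cN\to0 .
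\]
By \eqref{growth}, the right side has mass $O(\sigma)$ on discs of radius $\sigma$, locally uniformly. Interior estimates then bound $\tilde\phi$ in $C^{1/2}_{\rm loc}$. So $\tilde\phi\to\hat\phi\not\equiv0$ locally uniformly, with $|\hat\phi|\le|y|^{3/2}$.

In case (F), $|\chi|\le C\cN$ near $0$. So $\hat\phi$ is harmonic, and hence zero. In case (R), \eqref{layer} again gives \eqref{lin}, now with $\hat\omega=\lim\bar\omega(\ell\,\cdot)$ and $\hat\Omega\ge c$. The radial mode vanishes as before, and Lemma \ref{modes} removes the others. This is again a contradiction.

\emph{Step 3. We have $\tau=0$.} In the coordinates \eqref{coord}, the identities \eqref{poh} read
\[
Wa_i\Big(1+2\ep_i\int y_1\omega_i\,dy\Big)=\iint\Big(\frac12G_{\ep_i}+3D_{\ep_i}\Big)\omega_i(y)\omega_i(y')\,dy\,dy' .
\]
Subtract these, using $\int\omega_i=1$, \eqref{growth} and \eqref{ker}. With Step 2,
\[
W|\tau|\le C(1+W\ep)(|\tau|+\cN)\le C|\tau| .
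\]
Since $W\to\infty$, eventually $\tau=0$, and then $\cN=0$. The two coordinate systems coincide and $\chi=0$. Thus $\zeta_1=\zeta_2$, a contradiction.\qed

\section{Existence and nonlinear orbital stability}\label{s4}

The next lemma follows the standard arguments of \cite{BB,CLQZZ}. We denote by $\zeta_0^*$ the decreasing rearrangement of $\zeta_0$ on $[0,\infty)$.

\begin{lemma}\label{max}
Let $\zeta_0\ge0$ be bounded with $0<V<\infty$, and let $W>0$. Then $\Sigma(\zeta_0,W)\ne\emptyset$. After a translation, each nonzero maximizer $\zeta$ is Steiner symmetric in $z$ and supported in a bounded set depending only on $W$ and on bounds for $\kappa$ and $\|\zeta_0\|_\infty$. With $\Psi=\cG\zeta-Ws$,
\begin{equation}\label{EL}
\zeta(x)=\zeta_0^*\big(\nu(\{\Psi>\Psi(x)\})\big)\,1_{\Psi(x)>0}.
\end{equation}
In particular, if $\nu(\{\Psi>0\})\ge V$, then $\zeta$ is a ring of speed $W$ in $\cR(\zeta_0)$.
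\end{lemma}

\begin{proof}
For $0\le\xi\le\zeta$ we have
\begin{equation}\label{cut}
\cE(\zeta-\xi)=\cE(\zeta)-\int\Psi\xi\,d\nu+E(\xi).
\end{equation}
So removing vorticity from $\{\Psi\le0\}$ strictly increases $\cE$. Steiner symmetrization also increases $\cE$, strictly unless $\zeta$ is a translate of its symmetrization \cite[Theorems 3.7 and 3.9]{LL}.

By \eqref{Gb}, $\{\Psi>0\}\subset\{r\le R_0\}$ for all $\zeta\in\overline\cR(\zeta_0)$. If $\zeta$ is also Steiner symmetric, then $m(\{|z'-z|<|z|^{1/2}\})\le C|z|^{-1/2}$, and \eqref{Gb} gives $\{\Psi>0\}\subset\{|z|\le Z_0\}$. Thus a maximizing sequence can be taken in a fixed box, where $\cE$ is weakly continuous. This gives existence, symmetry and the support bound.

For a nonzero maximizer, $\Psi$ is strictly decreasing in $|z|$, so its level sets are null. Since $\overline\cR(\zeta_0)$ is convex, $\zeta$ maximizes $\xi\mapsto\int\Psi\xi\,d\nu$ on it. Every $\xi\in\overline\cR(\zeta_0)$ satisfies
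\[
\int_{\{\Psi>c\}}\xi\,d\nu\le\int_0^{\nu(\{\Psi>c\})}\zeta_0^*\qquad(c>0).
\]
The right side of \eqref{EL} is the only element which vanishes on $\{\Psi\le0\}$ and gives equality for all $c$. Integrating in $c$ proves \eqref{EL}. For the last assertion, choose $\mu\ge0$ with $\nu(\{\Psi>\mu\})=V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmR}]
By Section \ref{s3} and Lemma \ref{max}, it suffices to show that every maximizer has $\nu(\{\Psi>0\})\ge V$. Scale so that $\kappa=W=1$. Then $V\le1/\Lambda_K$. Rearranging $\zeta_0$ in a disc centred at $(1,0)$ gives $\max\cE\ge c\ln\Lambda_K-C$.

If a maximizer had $\nu(\{\Psi>0\})<V$, Lemma \ref{point} with $\Theta\equiv1/V$ and $\mu=0$ would give $\Psi\le C_Kr$. Then
\[
2\max\cE=\int(\Psi-s)\,dm\le\int\big(C_Kr-r^2/2\big)\,dm\le C_K^2/2 .
\]
This is impossible when $\Lambda_K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmS}]
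Under \eqref{hypR}, combine Theorem \ref{thmR} with Proposition \ref{crit}. If the assertion under \eqref{hypF} failed, there would be a sequence of controlled rings with $\Lambda\to\infty$, none of them stable. By \eqref{thin}, along a subsequence $\|\zeta\|_\infty V/\kappa$ is bounded and $\kappa^3/(VW^3)\to\infty$. This contradicts the first case.
\end{proof}

\section{Examples of non-uniqueness}\label{s5}

In this section $W=\frac1{4\pi}\ln\frac1\ep$.

\begin{proof}[Proof of Theorem \ref{thmN}(a)]
For $\beta\in[0,\frac12]$ consider the class of $\ep^{-2}(1_{A_1}+1_{A_2})$, where $A_2\subset A_1$, $\nu(A_1)=(1-\beta)\ep^2$ and $\nu(A_2)=\beta\ep^2$. For small $\ep$, Theorems \ref{thmR} and \ref{thmS} apply with $K=2$ for all $\beta$. They give a unique ring, which is stable and has the form
\[
\zeta_\beta=\ep^{-2}\big(1_{u>0}+1_{u>T_\ep(\beta)}\big),\qquad\text{where }T_\ep(0):=\max u .
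\]

The function $T_\ep$ is continuous. Indeed, let $\beta_j\to\beta$. The $\zeta_{\beta_j}$ are supported in a fixed box, so a subsequence converges weakly and its stream functions converge uniformly. The limit is Steiner symmetric, so the level sets of its $\Psi$ are null. Hence it is a ring in the class of $\beta$, and it equals $\zeta_\beta$. The two levels are determined by the volumes they enclose, so they converge too.

Fix $\beta$ and let $\ep\to0$. With $b^2=\int r^2dm$, Proposition \ref{conc} gives $Wb\to\infty$ and $b\ln\frac1\ep=\ln\frac1\ep+\frac32\ln b+O(1)$. So $b\to1$. The limiting vorticity is the sum of the indicators of concentric discs of areas $1-\beta$ and $\beta$. Therefore
\[
4\pi T_\ep(\beta)\to1-2\beta+\beta\ln\frac{1-\beta}\beta .
\]
This limit equals $1$ at $\beta=0$, exceeds $1.04$ at $\beta=\frac1{20}$, and vanishes at $\beta=\frac12$. On the other hand, $1<4\pi\cdot\frac2{25}<1.01$.

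Thus $T_\ep=\frac2{25}$ at some point of $(0,\frac1{20})$ and at some point of $(\frac1{20},\frac12)$. These give two of the required rings. The ring with $\beta=0$ is the third, since it has $\max u<\frac2{25}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmN}(b)]
For $b\in[6,8]$ let $\zeta_0=\ep^{-2}1_{A_1}+\ep^{-2b}1_{A_2}$, where $A_2\subset A_1$, $\nu(A_1)=\ep^2$ and $\nu(A_2)=\ep^{2b}$. By \eqref{EL}, a maximizer has the form $m=m_1+m_2$, where $m_1$ and $m_2$ have masses at most $1$ and densities at most $\ep^{-2}$ and $\ep^{-2b}$. By \eqref{Gb}, $\psi\le Cr\ln\frac{2+r}\ep$. So the support lies in $\{r\le R_0\}$, with $R_0$ independent of $\ep$.

\emph{Step 1. The limiting problem.} Let $\ep\to0$ with $b$ converging, and pass to weak limits of the $r$-marginals of $m_1$ and $m_2$. Let $p_j$ and $q_j$ be the masses of the limits at the atoms $r_j$ of their sum. For $r,r'\le R_0$,
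\[
G\le\frac{\sqrt{rr'}}{2\pi}\ln_+\frac1{|x-x'|}+C,\qquad \int_{B_\delta(x)}\ln_+\frac1{|x-x'|}\,dm_1'\le m_1(B_\delta(x))\ln\frac1\ep+C .
\]
The second bound holds for $m_2$ with an extra factor $b$. We use the bound for $m_1$ in the mixed term of the energy. Letting $\ep\to0$ and then $\delta\to0$, we obtain
\begin{equation}\label{gam}
\limsup\frac\cE W\le\sum_j\Big(r_j\big((p_j+q_j)^2+(b-1)q_j^2\big)-\frac{r_j^2}2(p_j+q_j)\Big)\le\sum_jh(p_j,q_j),
\end{equation}
where
\[
h(p,q)=\frac{\big((p+q)^2+(b-1)q^2\big)^2}{2(p+q)},\qquad h(0,0)=0 .
\]
The function $h$ is convex, since $X^2/Y$ is convex and increasing in $X\ge0$. Being rational and not affine in either variable, it is strictly convex in each. So on $[0,1]^2$,
\[
h(p,q)\le pq\,h(1,1)+p(1-q)h(1,0)+(1-p)q\,h(0,1),
\]
with equality only at the corners. Summing over $j$, we see that \eqref{gam} is at most
\[
\max\{h(1,1),\,h(1,0)+h(0,1)\}=\max\Big\{\frac{(b+3)^2}4,\frac{1+b^2}2\Big\}.
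\]
The first value is attained in the limit by concentric discs at radius $(b+3)/2$. The second is attained by separate discs at radii $1$ and $b$. So equality holds throughout. The two values coincide at $b=7$. It follows that either $\int r\,dm\to b+3$ and $b\le7$, or $\int r\,dm\to b+1$ and $b\ge7$.

\emph{Step 2. Maximizers are rings in $\cR(\zeta_0)$.} By \eqref{cut}, the lower bound just obtained, and \eqref{gam} applied to $m_2$ alone,
\[
\int\Psi\,dm_1\ge\cE(m)-\cE(m_2)\ge\big(\tfrac12-o(1)\big)W\to\infty .
\]
If $\nu(\{\Psi>0\})<\ep^2$, then \eqref{pt} holds for $\Psi$ with $\Theta\equiv\ep^{-2}$. Integrating it against $m_1$, whose density is at most $\ep^{-2}$, gives $\int\Psi\,dm_1\le C$. This is a contradiction, so the last assertion of Lemma \ref{max} applies.

\emph{Step 3. Two maximizers coexist.} Fix a small $\ep$. By Step 1, the number $\int r\,dm-b-2$ is nonzero for every maximizer and every $b\in[6,8]$. It is positive for $b=6$ and negative for $b=8$.

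Let $I_\pm$ be the set of $b$ for which some maximizer has $\pm(\int r\,dm-b-2)\ge0$. The classes $\overline\cR(\zeta_0)$ increase with $b$, and for $b'<b$ the measure $m_1+\ep^{2(b-b')}m_2$ is admissible for $b'$. So the maximal value is lower semicontinuous in $b$. Weak limits of maximizers are therefore maximizers, and $I_\pm$ are closed. They are nonempty and cover $[6,8]$, so they intersect. At a common point there are two maximizers with different values of $\int r\,dm$.
\end{proof}

\appendix

\section{Symmetry and a Liouville theorem}

We use the method of moving planes \cite{GNN} in a form which needs no continuity of the vorticity function. Fix a unit vector $\mathbf e$, and let $x^\lambda$ be the reflection of $x$ in $\{x\cdot\mathbf e=\lambda\}$. Put $H_\lambda=\{x\cdot\mathbf e>\lambda\}$ and $w_\lambda(x)=v(x^\lambda)-v(x)$.

\begin{lemma}\label{mp}
Let $v\in C^1(\R^n)$ satisfy $-\Delta v=\omega$ with $\omega$ bounded, and let $\lambda_*\ge-\infty$. Assume that:
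\begin{itemize}
\item[(i)] $w_\lambda(x)>0$ implies $\omega(x^\lambda)\ge\omega(x)$;
\item[(ii)] $\liminf w_\lambda\ge0$ at infinity in $H_\lambda$ for $\lambda>\lambda_*$, and $w_\lambda\not\equiv0$ for large $\lambda$;
\item[(iii)] for each $\lambda_1>\lambda_*$ there is a ball outside which $\omega(x^\lambda)\ge\omega(x)$ for all $\lambda\ge\lambda_1$ and $x\in H_\lambda$.
\end{itemize}
Then there is $\lambda_0\ge\lambda_*$ such that $w_\lambda>0$ in $H_\lambda$ for $\lambda>\lambda_0$, $\partial_{\mathbf e}v<0$ in $H_{\lambda_0}$, and $w_{\lambda_0}\equiv0$ if $\lambda_0>\lambda_*$.

In particular, let $v$ be, up to a constant, the Newtonian potential of a nonzero, compactly supported $\omega\ge0$. If {\rm(i)} holds, then $v$ is symmetric about a hyperplane normal to $\mathbf e$ and strictly decreasing away from it.
\end{lemma}

\begin{proof}
For large $\lambda$, $w_\lambda$ is superharmonic in $H_\lambda$ by (iii), and hence positive by (ii). Let $\lambda_0\ge\lambda_*$ be minimal such that $w_\lambda>0$ in $H_\lambda$ for all $\lambda>\lambda_0$. These $w_\lambda$ are superharmonic by (i), and Hopf's lemma gives the sign of $\partial_{\mathbf e}v$.

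Suppose that $\lambda_0>\lambda_*$ and $w_{\lambda_0}\not\equiv0$. As a limit, $w_{\lambda_0}$ is nonnegative and superharmonic. So the continuous function $w_\lambda(x)/(x\cdot\mathbf e-\lambda)$ is positive on $\overline{H_{\lambda_0}}$ for $\lambda=\lambda_0$. For $\lambda$ near $\lambda_0$, it stays positive on the part of $H_\lambda$ inside the ball of (iii). By (i) and (iii), these $w_\lambda$ are superharmonic in all of $H_\lambda$, and hence positive. This contradicts the minimality of $\lambda_0$.

For a Newtonian potential, (ii) and (iii) hold with $\lambda_*=-\infty$. Also $\lambda_0>-\infty$, since $v$ has the same limit at both ends of a line.
\end{proof}

\begin{lemma}\label{liou}
Let $R_t\in[0,\infty]$, $0<t<T$, be nonincreasing, with $R_t=\infty$ for small $t$. Let $Z,\bar Z\in C^1(\R^2)$, with $\bar Z$ radial, satisfy
\[
-\Delta Z=\int_0^T1_{A_t}\,dt,\qquad -\Delta\bar Z=\int_0^T1_{B_{R_t}}\,dt .
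\]
Here $A_t$ is a superlevel set of $Z$ of area $\pi R_t^2$, and $A_t=\R^2$ if $R_t=\infty$. If $|Z-\bar Z|\le C(1+|y|)$, then $Z$ is a translate of $\bar Z$ plus a constant.
\end{lemma}

\begin{proof}
We have $\nabla\bar Z=-\Omega(|y|)y$, where $\Omega$ decreases to a limit $\Omega_\infty>0$. Let $\phi=Z-\bar Z$. Arguing as for \eqref{width}, we see that for $0<R_t<\infty$,
\begin{equation}\label{w2}
|\phi|\le\gamma|y|+\sigma\quad\Longrightarrow\quad A_t\text{ has width }C(\gamma+\sigma/R_t).
\end{equation}
In particular, the widths are bounded for $R_t\ge1$.

Let $\Gamma_t=N*(1_{A_t}-1_{B_{R_t}})$. This density has mean zero. So if $A_t$ has width $w\le R_t/2$, then
\begin{equation}\label{w3}
|\Gamma_t(y)-\Gamma_t(0)|\le Cw\min(|y|,R_t).
\end{equation}
The set $\mathcal T=\{t:R_*\le R_t<\infty\}$ has measure tending to $0$ as $R_*\to\infty$. For fixed $R_*$, the $\Gamma_t$ with $R_t<R_*$ are uniformly bounded. Hence
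\[
\phi_0=\int_{\{R_t<\infty\}}\big(\Gamma_t-\Gamma_t(0)\big)\,dt=o(|y|).
\]
The function $\phi-\phi_0$ is harmonic with linear growth, so it is affine. Since $\bar Z(y+b)-\bar Z(y)=-\Omega_\infty b\cdot y+o(|y|)$, we may translate $Z$ so that $\phi=o(|y|)$. The hypotheses are preserved, and now $\phi-\phi_0$ is constant.

For $\gamma>0$ let $\sigma=\sup(|\phi|-\gamma|y|)<\infty$. By \eqref{w2} and \eqref{w3},
\[
|\phi|\le C(R_*)+C|\mathcal T|(\gamma|y|+\sigma).
\]
Fix a large $R_*$ with $C|\mathcal T|\le\frac12$. Then $\sigma\le2C(R_*)$ for every $\gamma$, so $\phi$ is bounded. Since the widths are bounded, $\Delta\phi\to0$ at infinity. The gradient estimate on large discs then gives $\nabla\phi\to0$ at infinity.

For $\lambda\ge\lambda_1>0$ and $y\in H_\lambda$, it follows that
\[
Z(y^\lambda)-Z(y)\ge2(y\cdot\mathbf e-\lambda)\big(\Omega_\infty\lambda_1-o(1)\big)>0\qquad\text{as }|y|\to\infty,
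\]
uniformly in $\lambda$. Indeed, the mean of $|\nabla\phi|$ over any segment ending at $y$ tends to zero. So Lemma \ref{mp} applies with $\lambda_*=0$, and it gives $\lambda_0=0$ for every $\mathbf e$. Thus $Z$ is radial and strictly decreasing. Then $A_t=B_{R_t}$ up to null sets, and $\phi$ is constant.
\end{proof}

\section{The radial problem and its linearization}

For smooth profiles, the next lemma is closely related to the Hardy inequality used by Gallay and \v Sver\'ak \cite{GS}.

\begin{lemma}\label{modes}
Let $\omega\ge0$ be nonzero, bounded and nonincreasing on $(0,\infty)$, and put $\Omega=\rho^{-2}\int_0^\rho\omega(\sigma)\sigma\,d\sigma$. Let $j\ge1$ be an integer, and let $w$ be a continuous solution of
\[
-(\rho w')'+j^2w/\rho=-\omega'w/\Omega\qquad\text{on }(0,\infty),
\]
with $w=O(\rho^{3/2})$ at $0$. If $j\ge2$, assume also that $w=o(\rho^2\Omega)$ at infinity. Then $w=0$.
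\end{lemma}

\begin{proof}
The function $v=\rho\Omega$ solves the equation with $j=1$. Hence $h=w/v$ satisfies
\[
(\rho v^2h')'=(j^2-1)v^2h/\rho,\qquad h(0+)=0 .
\]
If $j=1$, then $\rho v^2h'$ is constant. Since $v$ is comparable to $\rho$ near $0$, the constant is zero and $h=0$.

If $j\ge2$, then $(\rho v^2)'\le3v^2$, because $\Omega$ is nonincreasing. So the function $\rho$ is a supersolution. As $h=o(\rho)$ at infinity, the maximum principle gives $|h|\le\eta\rho$ for every $\eta>0$.
\end{proof}

The last lemma uses Lagrangian variables, as in the classical theory of radial pulsations of a star \cite{Edd}.

\begin{lemma}\label{rad}
Let $g$ be a vorticity function whose primitive $\Gamma$ is log-concave.
\begin{itemize}
\item[(i)] There is at most one radial decreasing $U\in C^1(\R^2)$ with $-\Delta U=g(U)$ and $\int g(U)=1$.
\item[(ii)] For such $U$, let $\omega=g(U)$, $\{U>0\}=B_{\rho_*}$ and $\Omega=-U'/\rho$. If a continuous function $w$ on $[0,\infty)$ solves $(\rho w')'=\omega'w/\Omega$ on $(0,\infty)$ and is constant for $\rho>\rho_*$, then $w=0$.
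\end{itemize}
\end{lemma}

\begin{proof}
On $(0,\infty)$, $g$ is locally Lipschitz, $\beta=\Gamma/g$ is nondecreasing, and $0\le\Gamma g'\le g^2$. Below, $g,g',\Gamma$ and $\beta$ are evaluated at $U$.

(i) Parametrize the circles in the core by the enclosed mass $M\in(0,1)$, and let $A(M)$ be the enclosed area. Then $A'=1/g$ and $dU/dM=-M/(4\pi Ag)$. So $Y=A\Gamma$ and $\lambda=\ln A$ satisfy
\[
Y'=\beta-\frac M{4\pi},\qquad Y=\frac\beta{\lambda'},\qquad \lambda=-\ln g-\ln\lambda' .
\]
For two solutions, put $q=\lambda_1'/\lambda_2'$. Then
\[
\big((Y_1-Y_2)(\lambda_1-\lambda_2)\big)'=-(\beta_1-\beta_2)\ln\frac{g_1}{g_2}-\beta_1\Big(\ln q-1+\frac1q\Big)-\beta_2(q-1-\ln q).
\]
All three terms on the right are nonpositive. The product on the left vanishes at $M=0$ and $M=1$, since $Y_i\to0$ there and $\lambda_1-\lambda_2$ is bounded. Thus $q\equiv1$, that is, $A_1g_1=A_2g_2$. Since $U_i=0$ at $M=1$, we get $U_1=U_2$ as functions of $M$, and then $A_1=A_2$.

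(ii) Put $M=\rho^2\Omega$, so that $M'=\rho\omega$, and let $Q=\omega w-Mw'/\rho$. The equation gives $(\rho^2Q)'=2\rho\omega w$. So $Q$ is continuous on $(0,\infty)$, and $Q(\rho_*)=0$.

On $(0,\rho_*)$ let $\xi=w'/(\rho\omega)$. Integrating the equation from $0$ and from infinity shows that $\xi$ is bounded. Put $Y=Q+2\Gamma\xi$. Since $\omega'=-g'M/\rho$ and $Q=g(w-M\xi)$ on $(0,\rho_*)$, we find
\[
2\xi+\rho\xi'=-\frac{g'}{g^2}Q,\qquad Y'=2\Gamma\xi' .
\]
Consequently
\[
\frac1\rho(\rho^2\xi Y)'=-\frac{g'}{g^2}\Big(1-\frac{\Gamma g'}{g^2}\Big)Q^2-\Gamma(\rho\xi')^2\le0 .
\]
The function $\rho^2\xi Y$ vanishes at both ends. So $\xi$ is constant, $Y\equiv0$, and $\xi(1-\Gamma g'/g^2)=0$ a.e. If $\xi\ne0$, then $\beta$ is constant on $(0,U(0))$, contrary to $0<\beta(t)\le t$. Hence $\xi=0$, $Q=0$ and $w=0$.
\end{proof}

\end{document}
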